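\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
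\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title{On the Chow groups of a hyperplane section}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lefschetz hyperplane theorem fails for the integral Chow group of codimension two cycles on smooth complex projective varieties. The cokernel of the restriction map can contain an element of any finite order, and the product of a Godeaux surface, a very general elliptic curve and $\PP^4$ is an example. In codimension three, injectivity fails as well. The proofs use reduced norms of Azumaya algebras to construct smooth ample divisors on which an unramified class of degree three vanishes.
\end{abstract}
\maketitle

\section{Introduction}

Let $Y$ be a smooth complex projective variety and let $X\subset Y$ be a smooth hyperplane section in some projective embedding. By the Lefschetz theorem, $H^{2i}(Y,\Z)\to H^{2i}(X,\Z)$ is bijective for $2i<\dim X$ and injective for $2i=\dim X$. The question whether the restriction map
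\begin{equation}\label{eq:res}
r^i\colon \CH^i(Y)\longrightarrow \CH^i(X)
\end{equation}
behaves in the same way goes back to Hartshorne \cite{Har}. For $i=1$ it does, with integer coefficients, by the Lefschetz theorem for Picard groups. With rational coefficients a positive answer is conjectured for all $i$, see \cite{Nor,Par}.

Two kinds of integral counterexamples to related statements are classical. Over a field which is not algebraically closed, Karpenko \cite{Kar} found $2$-torsion in $\CH^2$ of anisotropic $3$-fold Pfister quadrics and their neighbours, which have dimension up to $6$. Over $\C$, Koll\'ar's threefolds \cite{Kol} show that the integral Hodge conjecture need not pass to a hypersurface, but there $2i>\dim X$. We are not aware of an earlier counterexample over $\C$ for $i=2$ in the Lefschetz range $\dim X\geq5$.

Our starting point is a problem studied by Beauville \cite{Bea} for Enriques surfaces and by Alexandrou \cite{Ale} for Godeaux surfaces: when does a Brauer class vanish after pullback? An ample divisor of large dimension cannot kill a Brauer class. We show that it can kill the cup product of a Brauer class with a class of degree one, and that this creates new algebraic cycles.

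\begin{theorem}\label{thm:main}
Let $S$ be a smooth complex projective surface such that $H^3(S,\Z)$ has an element of order $n\geq2$, and let $E$ be a very general elliptic curve. Put $Y=S\times E\times\PP^m$, where $m\in\{3,4\}$. Then $Y$ has a smooth hyperplane section $X$, of dimension $m+2\geq5$, carrying an $n$-torsion class in $\CH^2(X)$ whose image in the cokernel of
\[
r^2\colon\CH^2(Y)\longrightarrow\CH^2(X)
\]
has order $n$. If $n=3$, the same holds for $m\in\{5,6\}$.
\end{theorem}

Such surfaces exist for every $n$ \cite{Ser}. The failure is visible in cohomology, as the following variant makes explicit.

\begin{corollary}\label{cor:godeaux}
Let $S$ be a Godeaux surface with fundamental group $\Z/5$, let $E$ be a very general elliptic curve, and put $Y=S\times E\times\PP^5$. The algebraic classes have index $25$ in $H^4(Y,\Z)$. There is a smooth sixfold $X\subset Y$, the complete intersection of two very ample divisors, on which every class in $H^4(X,\Z)\cong H^4(Y,\Z)$ is algebraic.
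\end{corollary}

The method also applies to the varieties with which Atiyah and Hirzebruch \cite{AH} disproved the integral Hodge conjecture. A \emph{Godeaux--Serre variety} for a finite group $G$ is a quotient $\tilde X/G$, where $G$ acts linearly on $\PP^N$ and freely on a smooth complete intersection $\tilde X\subset\PP^N$ defined by invariant forms. In degrees below its dimension, it has the cohomology of $BG\times B\Gm$. The Chow ring of $BG\times B\Gm$, introduced by Totaro \cite{Tot99}, is therefore the natural candidate for its Chow groups in small codimension.

\begin{theorem}\label{thm:gs}
Let $G=(\Z/n)^k$ with $n\geq2$ and $k\geq3$. Let $d\in\{5,6\}$, or let $n=3$ and $d\in\{7,8\}$. There is a Godeaux--Serre variety $X$ for $G$, of dimension $d$, on which all of $H^4(X,\Z)$ is algebraic. The cokernel of $\CH^2(BG\times B\Gm)\to\CH^2(X)$ contains $(\Z/n)^{\binom k3}$.
\end{theorem}

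For $n=2$ and $n=3$, the respective bounds $d\leq6$ and $d\leq8$ are optimal (Proposition \ref{prp:sharp}).

The map $r^2$ is injective on torsion as soon as $\dim X\geq3$, because the torsion of $\CH^2$ embeds in $H^3(-,\Q/\Z)$ \cite{MS,CTSS}. Our last main result shows that this breaks down in the next codimension.

\begin{theorem}\label{thm:inj}
For every $n\geq2$ there is a smooth complex projective variety $Y$ with a smooth hyperplane section $X$ of dimension $6$, such that the kernel of
\[
r^3\colon\CH^3(Y)\longrightarrow\CH^3(X)
\]
contains $(\Z/n)^2$. For $n=3$, one can also have $\dim X=7$ or $8$.
\end{theorem}

All these results concern torsion and special members of a linear system. They do not affect the conjecture with rational coefficients, and we do not know whether $r^2$ can fail to be surjective when $\dim X\geq9$.

\subsection{A splitting technique}
Let $\sA$ be an Azumaya algebra of degree $n$ on $Y$. A \emph{normed $\sA$-module} is a right $\sA$-module $\sM$, locally free of rank one, together with a form $\nu\colon\sM\to\sO_Y$ of degree $n$ such that, for every local generator $e$, the function $\nu(e)$ is a unit and $\nu(ea)=\nu(e)\Nrd(a)$. The local classes $[\sA]\cup(\nu(e))$ define an unramified class
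\[
\rho(\sA,\sM)\in H^3_{\nr}(Y,\Z/n),
\]
see Section \ref{sec:tech}. The results above are deduced from the following statement.

\begin{theorem}\label{thm:tech}
Let $Y$ be a smooth complex projective variety. For $1\leq i\leq s$, let $\sM_i$ be a normed module over an Azumaya algebra $\sA_i$ of degree $n_i\geq 2$ on $Y$. Put $d=\dim Y-s$. Assume that $1\leq d\leq6$, or that all $n_i$ equal $3$ and $1\leq d\leq8$. If $L$ is sufficiently ample, there is a smooth connected complete intersection $X\subset Y$ of divisors in $|L^{n_1}|,\dots,|L^{n_s}|$ such that
\[
\rho(\sA_i,\sM_i)|_X=0\quad\text{for all }i.
\]
\end{theorem}

\subsection{Outline of the proofs}
The divisors in Theorem \ref{thm:tech} have equations $\Nrd(x)=\nu(y)$, where $x$ and $y$ are general sections of $\sA\otimes L$ and $\sM\otimes L$. This is a homogeneous form of the splitting variety $\Nrd(x)=\lambda$ of Merkurjev and Suslin \cite{MS}; for $n=2$ it is the Pfister quadric in Karpenko's example. The choice of homogenization matters. The obvious one, $\Nrd(x)=\lambda t^n$, is singular in codimension $5$ in the ambient space and gives nothing in the Lefschetz range. The hypersurface $\det x=\det y$ is singular only in codimension $8$, whatever the value of $n$. For $n=3$, the norm form of an Albert algebra raises $8$ to $10$.

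If a class in $H^3(X,\Z/n)$ vanishes at the generic point, its Bockstein is algebraic. For Theorem \ref{thm:main} we apply this to a class whose Bockstein is not algebraic on $Y$, by a degeneration argument of Benoist and Ottem \cite{BeO}. For Theorem \ref{thm:inj} we use an unramified class which does not come from global cohomology. Killing it makes a codimension two cycle divisible by $n$, and a theorem of Schoen \cite{Sch} turns this into an element of the kernel of $r^3$.

\section{Preliminaries}

\subsection{Conventions and notations}
Varieties are irreducible and defined over $\C$. We fix an isomorphism $\mu_n\cong\Z/n$ and identify singular and \'etale cohomology with finite coefficients. The Bockstein $H^i(-,\Z/n)\to H^{i+1}(-,\Z)$ is denoted by $\beta$. We write $(f)\in H^1(-,\Z/n)$ for the Kummer class of a unit $f$, and $[\sA]\in H^2(-,\Z/n)$ for the class of an Azumaya algebra of degree $n$. A statement about sufficiently ample line bundles holds for all large powers of any given ample line bundle. Pullbacks along projections are omitted from the notation.

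\subsection{Unramified cohomology and torsion cycles}
Let $Y$ be smooth. The group $H^i_{\nr}(Y,\Z/n)$ consists of the global sections of the Zariski sheaf associated with $U\mapsto H^i(U,\Z/n)$. It is contravariant for all morphisms of smooth varieties. By Bloch--Ogus theory \cite{BO}, it injects into $H^i(\C(Y),\Z/n)$, and there is an exact sequence
\begin{equation}\label{eq:BO}
H^3(Y,\Z/n)\longrightarrow H^3_{\nr}(Y,\Z/n)\overset{d_2}{\longrightarrow}\CH^2(Y)\otimes\Z/n,
\end{equation}
compatible with pullbacks and with change of coefficients. In the limit we obtain the same sequence with coefficients in $\Q/\Z$.

The next lemma is standard, cf.\ \cite{CTSS}. We include the argument.

\begin{lemma}\label{lem:bock}
Let $X$ be a smooth projective variety, and let $a\in H^3(X,\Z/n)$ vanish in $H^3(\C(X),\Z/n)$. Then $\beta(a)$ is the class of a cycle $z\in\CH^2(X)$ with $nz=0$.
\end{lemma}

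\begin{proof}
The class $a$ comes from some $b\in H^3_D(X,\Z/n)$, where $D$ is a reduced divisor. Choose a closed subset $W\subset D$, of codimension at least two in $X$, such that $D\setminus W$ is smooth. After enlarging $W$, the image of $b$ in
\[
H^3_{D\setminus W}(X\setminus W,\Z/n)\cong H^1(D\setminus W,\Z/n)
\]
is the Kummer class of a unit $f$. It lifts to the class $\tilde f\in H^1(D\setminus W,\Z)$ defined by $f\colon D\setminus W\to\C^*$.

Consider the exact sequence of integral singular cochain complexes
\[
0\to C^*(X,X\setminus W)\to C^*(X,X\setminus D)\to C^*(X\setminus W,X\setminus D)\to0 .
\]
Lift a cocycle representing $b$ to a cochain $c$ of the middle complex. After changing $c$ by a coboundary and a multiple of $n$, its image on the right is a cocycle representing $\tilde f$. Then $dc$ lies in the left complex and represents the boundary of $\tilde f$. This boundary is $\pm\operatorname{div}(f)$ in $H^4_W(X,\Z)$, the free abelian group on the codimension two components of $W$.

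We have $dc=nc'$ in the middle complex. Since the right complex is torsion-free, $c'$ is a cocycle of the left complex. Its class in $H^4_W(X,\Z)$ is a cycle $z$ with $nz=\pm\operatorname{div}(f)$, and its class in $H^4(X,\Z)$ is $\beta(a)$.
\end{proof}

\begin{lemma}\label{lem:norm}
Let $F$ be a field containing $\C$, let $A$ be a central simple $F$-algebra of degree $n$, and let $\lambda\in F^*$. Then $[A]\cup(\lambda)=0$ in $H^3(F,\Z/n)$ in each of the following cases:
\begin{enumerate}
\item $\lambda\in\Nrd(A^*)$;
\item $n=3$ and the cubic form
\[
\Nrd(a)+\lambda\Nrd(b)+\lambda^{-1}\Nrd(c)-\Trd(acb)
\]
has a non-trivial zero in $A\oplus A\oplus A$.
\end{enumerate}
\end{lemma}

\begin{proof}
A non-zero reduced norm is a product of norms from finite splitting fields of $A$ \cite[\S2.6]{GS}. So (1) follows from the projection formula. The form in (2) is the norm form of the first Tits construction $J(A,\lambda^{-1})$. By a theorem of Tits it is anisotropic unless $\lambda$ is a reduced norm \cite[\S39]{KMRT}. Hence (2) reduces to (1).
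\end{proof}

\section{Main Technical Result}\label{sec:tech}

Let $Y$ be a smooth variety and $(\sM,\nu)$ a normed module over an Azumaya algebra $\sA$ of degree $n$. A generator $e$ of $\sM$ over a Zariski open set $U$ gives a class
\[
[\sA]\cup(\nu(e))\in H^3(U,\Z/n).
\]
Changing $e$ multiplies $\nu(e)$ by a reduced norm. By Lemma \ref{lem:norm}(1), all these classes therefore agree at the generic point. They glue to a class $\rho(\sA,\sM)\in H^3_{\nr}(Y,\Z/n)$, whose formation commutes with pullback along any morphism of smooth varieties.

\begin{example}\label{ex:cup}
A class $w\in H^1(Y,\Z/n)$ is given by a line bundle $P$ with a trivialization of $P^{\otimes n}$. The reduced norm $\sA\otimes P\to P^{\otimes n}\cong\sO_Y$ makes $\sA\otimes P$ a normed module. Up to sign, $\rho(\sA,\sA\otimes P)$ is the image of the global class $[\sA]\cup w$.
\end{example}

\begin{example}\label{ex:group}
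Let $\Gamma=(\SL_n\times\SL_n)/\mu_n$, with $\mu_n$ embedded diagonally. It acts on $n\times n$ matrices in two ways, by $(g,h)\cdot x=hxh^{-1}$ and by $(g,h)\cdot y=gyh^{-1}$. Twisting by a $\Gamma$-torsor gives an Azumaya algebra $\sA$ and a right module $\sM$, and the determinant descends to a form $\nu$ on $\sM$. The module $\sM$ is projective and has the same rank as $\sA$, so it is Zariski locally free of rank one. Thus $\sM$ is a normed module. Example \ref{ex:cup} is the case of a torsor induced along $\PGL_n\times\mu_n\to\Gamma$, $(h,\xi)\mapsto(\xi h,h)$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:tech}]
Suppose first that $d\leq6$. Consider the hypersurface
\[
D_n=\{(x,y)\in M_n(\C)\times M_n(\C)\mid \det x=\det y\}.
\]
The partial derivatives of its equation are, up to sign, the minors of size $n-1$ of $x$ and of $y$. Its singular locus therefore consists of the pairs of matrices which both have rank at most $n-2$. This locus has codimension $4+4=8$ in the ambient space, hence codimension $7$ in $D_n$. Moreover $\{\det y=0\}$ has codimension one in $D_n$.

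Choose $L$ very ample and such that
\[
\sW=\bigoplus_{i=1}^s(\sA_i\oplus\sM_i)\otimes L
\]
is globally generated. The equations $\Nrd(x_i)=\nu_i(y_i)$, with values in $L^{n_i}$, define a closed subscheme $\sD$ of the total space of $\sW$. \'Etale locally on $Y$, it is the product of $Y$ with $\prod_iD_{n_i}$. Put $H=H^0(Y,\sW)$. The evaluation map from $Y\times H$ to the total space of $\sW$ is smooth and surjective. Hence the preimage $\sX\subset Y\times H$ of $\sD$ has pure dimension $d+\dim H$, its singular locus has codimension $7$ in $\sX$, and each locus $\{\nu_i(y_i)=0\}$ has codimension one in $\sX$.

As $d\leq6$, the singular locus of $\sX$ does not dominate $H$. By generic smoothness, the fibre $X$ over a general section $(x_i,y_i)_i\in H$ is smooth of dimension $d$. It is a complete intersection of divisors in the systems $|L^{n_i}|$, so it is non-empty and connected. By a dimension count, no $\nu_i(y_i)$ vanishes identically on $X$.

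Trivialize $L$ at the generic point of $X$. Over $\C(X)$, the element $y_i$ has non-zero norm and so generates $\sM_i$. Consequently
\[
\rho(\sA_i,\sM_i)|_{\C(X)}=[\sA_i]\cup(\nu_i(y_i))=[\sA_i]\cup(\Nrd(x_i))=0
\]
by Lemma \ref{lem:norm}(1). An unramified class which vanishes at the generic point is zero, so the first case is proved.

Now let all $n_i$ equal $3$ and $d\leq8$. We use the first Tits construction over a base, as in \cite{PST}. The dual $\sM^\vee=\mathcal Hom_{\sA}(\sM,\sA)$ of a normed module carries a cubic form $\nu^\vee$, determined by $\nu^\vee(\varphi)\nu(y)=\Nrd(\varphi(y))$. On $\sA\oplus\sM\oplus\sM^\vee$ consider
\begin{equation}\label{eq:albert}
N(x,y,\varphi)=\Nrd(x)+\nu(y)+\nu^\vee(\varphi)-\Trd\bigl(x\,\varphi(y)\bigr).
\end{equation}
In terms of a generator $e$ of $\sM$, this is the form of Lemma \ref{lem:norm}(2) with $\lambda=\nu(e)$. \'Etale locally it is the norm of the split Albert algebra $\C^{27}$. The singular locus of $\{N=0\}\subset\C^{27}$ is the cone over the Cayley plane, which has dimension $17$, hence codimension $9$ in the hypersurface.

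Repeat the construction above with the equations \eqref{eq:albert}. Since $d\leq8$, general sections define a smooth connected complete intersection $X$ along which they avoid the singular loci. In particular they do not vanish on $X$. Each of the cubic forms thus has a non-trivial zero over $\C(X)$, and Lemma \ref{lem:norm}(2) concludes the proof.
\end{proof}

Combining Theorem \ref{thm:tech}, Example \ref{ex:cup} and Lemma \ref{lem:bock}, we get the form in which the result will mostly be used.

\begin{corollary}\label{cor:alg}
Let $Y$, $\sA_i$, $n_i$ and $d$ be as in Theorem \ref{thm:tech}, and let $w_i\in H^1(Y,\Z/n_i)$. For $L$ sufficiently ample, there is a smooth connected complete intersection $X$ of divisors in $|L^{n_1}|,\dots,|L^{n_s}|$ such that each class $[\sA_i]\cup w_i$ vanishes at the generic point of $X$. In particular, $\beta([\sA_i]\cup w_i)|_X$ is the class of an $n_i$-torsion element of $\CH^2(X)$. \qed
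\end{corollary}

\section{A specialization argument}

The following proposition supplies classes which are not algebraic on the ambient variety. The idea of degenerating the elliptic factor is due to Benoist and Ottem \cite{BeO}, who treated Enriques surfaces; see also \cite{CT}.

\begin{proposition}\label{prp:spec}
Let $S$ be a smooth projective variety defined over a countable algebraically closed subfield $k\subset\C$, and let $E$ be an elliptic curve with $j(E)\notin k$. Then every algebraic class in $H^4(S\times E,\Z)$ has trivial K\"unneth component in $H^3(S,\Z)\otimes H^1(E,\Z)$.
\end{proposition}

\begin{proof}
Let $\sE\to\PP^1$ be a Lefschetz pencil of plane cubics defined over $k$. Then $E\cong\sE_b$ for a point $b\notin\PP^1(k)$. Since $H_1(\PP^2,\Z)=0$, the group $H_1(E,\Z)$ is generated by vanishing cycles. It therefore suffices to prove that the slant product $[Z]/\gamma\in H^3(S,\Z)$ is zero for every subvariety $Z\subset S\times E$ of codimension two and every vanishing cycle $\gamma$.

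The relative Hilbert scheme of $S\times\sE\to\PP^1$ is defined over $k$, so a component containing the point $[Z]$ dominates $\PP^1$. Normalizing a curve through this point which dominates $\PP^1$, we find a finite morphism $B\to\PP^1$ from a smooth projective curve, a point $b'$ over $b$, and a flat family $\sZ\subset S\times\sE_B$ with $\sZ_{b'}=Z$. Let $\sE^\circ\subset\sE_B$ be the locus where the projection to $B$ is smooth. Then $\sZ$ defines an algebraic class
\[
\xi\in H^4(S\times\sE^\circ,\Z)
\]
which restricts to $[Z]$ over $b'$.

The cycle $\gamma$ vanishes along a path from $b$ to a critical value of the pencil. Lift this path to a path in $B$ from $b'$ to a point $o$. The fibre $\sE^\circ_o$ is the smooth locus $\C^*$ of a nodal cubic. In $\sE^\circ$, the cycle $\gamma$ is homologous to a circle $\gamma_o\subset\C^*$, so
\[
[Z]/\gamma=(\xi|_{S\times\C^*})/\gamma_o .
\]
The class $\xi|_{S\times\C^*}$ is algebraic. As $\CH^2(S)\to\CH^2(S\times\C^*)$ is surjective, it is pulled back from $S$. Its slant product with $\gamma_o$ is therefore zero.
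\end{proof}

\section{Main Application: Products with an Elliptic Curve}

\begin{lemma}\label{lem:surface}
Let $S$ be a smooth projective surface and let $\tau\in H^3(S,\Z)$ have order $n$. There is an Azumaya algebra $\sA$ of degree $n$ on $S$ with $\beta[\sA]=\tau$.
\end{lemma}

\begin{proof}
Write $\tau=\beta(b)$ with $b\in H^2(S,\Z/n)$. The Bockstein kills classes of line bundles, so the Brauer class of $b$ has order exactly $n$. By de Jong's theorem \cite{dJ}, its index over $\C(S)$ is $n$. A maximal order on $S$ in the corresponding division algebra is an Azumaya algebra $\sA$, because $S$ is regular of dimension two and the class is unramified \cite{AG}. The difference $[\sA]-b$ is the class of a line bundle, hence $\beta[\sA]=\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\tau\in H^3(S,\Z)$ have order $n$, and take $\sA$ as in Lemma \ref{lem:surface}. Choose a primitive class $\omega\in H^1(E,\Z)$, with reduction $w$ modulo $n$. Then
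\begin{equation}\label{eq:zeta}
\zeta\coloneqq\beta([\sA]\cup w)=\tau\otimes\omega .
\end{equation}
By Corollary \ref{cor:alg} with $s=1$, there is a smooth very ample divisor $X\subset Y$ and a cycle $z\in\CH^2(X)$ with $nz=0$ and $[z]=\zeta|_X$.

Suppose that $lz=r^2(z')$ for an integer $l$ and some $z'\in\CH^2(Y)$. Restriction is injective on $H^4(-,\Z)$, so $[z']=l\zeta$. Restricting to $S\times E\times\{\mathrm{pt}\}$, we see that $l\tau\otimes\omega$ is algebraic on $S\times E$. Proposition \ref{prp:spec} gives $l\tau=0$, that is, $n\mid l$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:godeaux}]
For a Godeaux surface, $H^1(S,\Z)=0$, the group $H^2(S,\Z)$ is algebraic, and $H^3(S,\Z)\cong\Z/5$. All K\"unneth summands of $H^4(Y,\Z)$ are therefore algebraic, except for
\[
H^3(S,\Z)\otimes H^1(E,\Z)\cong(\Z/5)^2 .
\]
By Proposition \ref{prp:spec}, algebraic classes have no component in this summand, so they have index $25$. The summand is generated by two classes of the form \eqref{eq:zeta}. Corollary \ref{cor:alg} with $s=2$ gives a sixfold $X$ on which both are algebraic, and $H^4(Y,\Z)\cong H^4(X,\Z)$ by the Lefschetz theorem.
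\end{proof}

\begin{remark}
The divisor in Theorem \ref{thm:main} has to be special. Take $m=4$. The conormal bundle of the threefold $T=S\times E\times\{\mathrm{pt}\}$ has rank $4$. So for $L$ sufficiently ample, a general member of $|L^n|$ containing $T$ is smooth. On this member $\zeta$ is not algebraic, since it is not algebraic on $T$. Thus the group of algebraic classes in $H^4$ jumps in a family of hyperplane sections of dimension $6$, although the Hodge structure on $H^4$ is constant.
\end{remark}

\section{Application II: Godeaux--Serre Varieties}

Let $G=(\Z/n)^k$, and let $u_1,\dots,u_k\in H^1(G,\Z/n)$ be the projections. For a triple $I=\{a<b<c\}\subset\{1,\dots,k\}$, put
\[
\zeta_I=\beta(u_a\cup u_b\cup u_c)\in H^4(G,\Z).
\]
Let $C\subset H^4(G,\Z)$ be the subgroup generated by the products $\beta(u_a)\beta(u_b)$.

\begin{lemma}\label{lem:group}
The quotient $H^4(G,\Z)/C$ is a free $\Z/n$-module with basis $(\zeta_I)_I$.
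\end{lemma}

\begin{proof}
By the K\"unneth formula, $C$ is free of rank $\binom{k+1}2$ over $\Z/n$, and $H^4(G,\Z)$ is free of rank $\binom{k+1}2+\binom k3$. Pullback along $\Z^k\to G$ gives a map
\[
H^4(G,\Z)\cong H^3(G,\Q/\Z)\longrightarrow H^3(\Z^k,\Q/\Z).
\]
It kills $C$, because $\beta(u_a)\beta(u_b)=\beta(u_a\cup\beta(u_b))$ and $\beta(u_b)$ vanishes on $\Z^k$. It sends the $\zeta_I$ to a basis of the $n$-torsion of the target. Comparing orders proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gs}]
Put $s=\binom k3$. By Serre's construction \cite{Ser}, there is a Godeaux--Serre variety $Y_0$ for $G$ of dimension $d+s$. Let $L$ be a large power of the line bundle on $Y_0$ obtained by descending $\sO(1)$.

For $I=\{a<b<c\}$, let $\sA_I$ be the cyclic Azumaya algebra of degree $n$ associated with the torsors $u_a$ and $u_b$, and put $w_I=u_c$. The Brauer class of $\sA_I$ is that of $\pm u_a\cup u_b$. Corollary \ref{cor:alg} gives a smooth complete intersection $X\subset Y_0$ of $s$ members of $|L^n|$ at whose generic point all products $u_a\cup u_b\cup u_c$ vanish. By Lemma \ref{lem:bock}, each $\zeta_I|_X$ is the class of an $n$-torsion cycle $z_I$.

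Sections of $L^n$ lift to invariant forms, by projective normality of complete intersections and averaging over $G$. So $X$ is a Godeaux--Serre variety. Since $d\geq5$, the Lefschetz theorem gives
\[
H^4(X,\Z)\cong H^4(BG\times B\Gm,\Z)=H^4(G,\Z)\oplus H^2(G,\Z)\,h\oplus\Z h^2,
\]
where $h$ is the generator of $H^2(B\Gm,\Z)$. The Chow ring of $BG\times B\Gm$ is generated by first Chern classes of characters \cite{Tot99}. Hence the image of $\CH^2(BG\times B\Gm)$ in this group is $C\oplus H^2(G,\Z)h\oplus\Z h^2$. By Lemma \ref{lem:group}, the classes $[z_I]$ form a $\Z/n$-basis of the quotient. Both assertions follow.
\end{proof}

For the primes $2$ and $3$, the construction reaches the last dimension in which the obstruction of Atiyah and Hirzebruch can vanish. This gives further counterexamples for $r^2$, which involve no very general choice.

\begin{proposition}\label{prp:sharp}
Let $n=p\in\{2,3\}$ and $k\geq3$.
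\begin{enumerate}
\item On a Godeaux--Serre variety for $G$ of dimension at least $2p+3$, no non-trivial $\Z/p$-linear combination of the $\zeta_I$ is algebraic.
\item There is a Godeaux--Serre variety $Y$ for $G$ of dimension $2p+3$ with a smooth hyperplane section $X$ such that the cokernel of $\CH^2(Y)\to\CH^2(X)$ contains $(\Z/p)^{\binom k3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is the argument of \cite{AH}. Pass to the \'etale cover corresponding to a coordinate subgroup $(\Z/p)^3\subset G$ on which the combination is non-trivial. This reduces us to $k=3$ and the single class $\zeta_I$. The Milnor operation $Q_1$, of degree $2p-1$, vanishes on algebraic classes modulo $p$, while $Q_1\zeta_I\neq0$ in $H^{2p+3}(G,\Z/p)$. By the Lefschetz theorem, the latter group injects into the cohomology of a Godeaux--Serre variety of dimension at least $2p+3$.

For (2), take $X\subset Y_0$ as in the previous proof, with $d=2p+2$. Let $Y\subset Y_0$ be defined by $s-1$ general linear combinations of the $s$ equations of $X$. It is smooth away from $X$ by Bertini's theorem, and smooth along $X$ because the differentials of the equations are independent there. Thus $Y$ is a Godeaux--Serre variety and $X$ is a hyperplane section of $Y$. Since $H^4(Y,\Z)\cong H^4(X,\Z)$, part (1) shows that the cycles $z_I$ are independent over $\Z/p$ modulo the image of $\CH^2(Y)$.
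\end{proof}

\section{Application III: Failure of Injectivity}

We need a normed module whose invariant does not come from global cohomology. We find it on a projective approximation of $B\Gamma$, where $\Gamma$ is the group of Example \ref{ex:group}. This group was used in the study of cycle maps by Totaro \cite{Tot97} for $n=2$ and by Kameko \cite{Kam} for prime $n$; see also \cite{Ant}. Approximations of this kind are standard, cf.\ \cite{Eke}. We arrange for ours to contain a prescribed threefold.

\begin{lemma}\label{lem:approx}
Let $T$ be a smooth projective threefold with a $\Gamma$-torsor. There is a smooth projective sixfold $V$ containing $T$ such that the torsor extends to $V$ and $H^3(V,\Q/\Z)=0$.
\end{lemma}

\begin{proof}
Choose a faithful representation $R$ of $\Gamma$ with a trivial direct summand $\C$. For large $N$, let $U\subset R^N$ be the open set of tuples which span $R$. Its complement has codimension $N-\dim R+1$. Because of the trivial summand, $\Gamma\times\Gm$ acts freely on $U$, where $\Gm$ acts by scaling. Since $\Gamma$ is closed in $\SL(R)$, the $\Gamma$-orbit of a point of $U$ is closed in $R^N$. The points of $U/\Gm$ are therefore stable, and
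\[
Q^\circ=U/(\Gamma\times\Gm)
\]
is a smooth open subset of the projective variety $Q=\PP(R^N)/\!\!/\Gamma$. It carries the $\Gamma$-torsor $U/\Gm$. The boundary $Q\setminus Q^\circ$ has codimension at least $N-\dim R+1-\dim\Gamma$, which we may assume to be at least $7$. In particular $U$ is $3$-connected, so
\begin{equation}\label{eq:pi}
\pi_1(Q^\circ)=\pi_0(\Gamma\times\Gm)=0,\qquad \pi_3(Q^\circ)=\pi_2(\Gamma\times\Gm)=0 .
\end{equation}

Let $\mathcal R$ be the vector bundle on $T$ associated with $R$. Choose a very ample line bundle $M$ such that $\mathcal R\otimes M$ is globally generated. For $N$ large, we can pick $N$ sections which span $H^0(T,\mathcal R\otimes M)$. They define a morphism $T\to Q^\circ$ under which $U/\Gm$ pulls back to the given torsor. The coordinates in the trivial summand define a morphism from a neighbourhood of the image to $\PP^{N-1}$. The composite $T\to\PP^{N-1}$ is given by a spanning set of sections of $M$, so it is a closed embedding. Hence $T\to Q^\circ$ is a closed embedding.

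Put $q=\dim Q$, and let $V\subset Q$ be cut out by $q-6$ general hypersurfaces of the same large degree which contain $T$. Then $V$ misses $Q\setminus Q^\circ$, and it is smooth of dimension $6$ away from $T$. Along $T$, the differentials of the equations are $q-6$ general sections of a globally generated twist of the conormal bundle, which has rank $q-3$. They are linearly dependent only in codimension $4>\dim T$. Thus $V$ is smooth.

The tuples of equations of this degree which define a smooth sixfold inside $Q^\circ$ form a Zariski open subset of a vector space. By Ehresmann's theorem, $V$ is therefore diffeomorphic to a general such complete intersection $V'$. The Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S1.2]{GM} gives $\pi_i(V')\cong\pi_i(Q^\circ)$ for $i<6$. So $V$ is connected and, by \eqref{eq:pi}, simply connected with $\pi_3(V)=0$. For a simply connected space the Hurewicz map $\pi_3\to H_3$ is surjective. Hence $H_3(V,\Z)=0$ and $H^3(V,\Q/\Z)=0$.
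\end{proof}

\begin{proposition}\label{prp:cycle}
For every $n\geq2$ there is a smooth projective sixfold $V$ with an Azumaya algebra $\sA$ of degree $n$ and a normed $\sA$-module $\sM$ which have the following property. If $z\in\CH^2(V)$ represents $d_2\,\rho(\sA,\sM)\in\CH^2(V)\otimes\Z/n$, then $z\otimes\frac1n$ has order $n$ in $\CH^2(V)\otimes\Q/\Z$.
\end{proposition}

\begin{proof}
Take $S$, $E$, $\tau$, $\omega$, $w$ and the algebra on $S$, now denoted by $\sA_0$, as in the proof of Theorem \ref{thm:main}. Put $T=S\times E$ and $a=[\sA_0]\cup w$. By Example \ref{ex:group}, the pair $(\sA_0,w)$ defines a $\Gamma$-torsor on $T$. Extend it to a sixfold $V$ as in Lemma \ref{lem:approx}, and let $(\sA,\sM)$ be the associated algebra and normed module. Then $\rho=\rho(\sA,\sM)$ restricts on $T$ to the image of $\pm a$.

We claim that $\rho$ has order $n$ in $H^3_{\nr}(V,\Q/\Z)$. Suppose that $l\rho$ vanishes there. Then for some multiple $n'$ of $n$, the image of $la$ in $H^3(T,\Z/n')$ vanishes at the generic point. Its Bockstein is $l\tau\otimes\omega$, which is then algebraic by Lemma \ref{lem:bock}. Proposition \ref{prp:spec} gives $n\mid l$, as claimed.

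Since $H^3(V,\Q/\Z)=0$, the sequence \eqref{eq:BO} shows that
\[
d_2\colon H^3_{\nr}(V,\Q/\Z)\longrightarrow\CH^2(V)\otimes\Q/\Z
\]
is injective. It sends $\rho$ to $z\otimes\frac1n$.
\end{proof}

We use the following theorem of Schoen \cite[Theorem 0.2]{Sch}. Let $V_k$ be a smooth projective variety over an algebraically closed subfield $k\subset\C$, and let $E'$ be a complex elliptic curve with $j(E')\notin k$. Then the exterior product
\begin{equation}\label{eq:schoen}
\CH^i(V_k)\otimes\CH^1(E')_{\mathrm{tors}}\longrightarrow\CH^{i+1}(V_\C\times E')
\end{equation}
is injective.

\begin{proof}[Proof of Theorem \ref{thm:inj}]
Take $V$, $\sA$, $\sM$ and $z$ as in Proposition \ref{prp:cycle}. Choose a countable algebraically closed field $k\subset\C$ over which $V$ and $z$ are defined, and an elliptic curve $E'$ with $j(E')\notin k$. The element $z\otimes\frac1n$ has order $n$ in $\CH^2(V_k)\otimes\Q/\Z$, since it has order $n$ after extension to $\C$. As $\CH^1(E')_{\mathrm{tors}}\cong(\Q/\Z)^2$, the injectivity of \eqref{eq:schoen} shows that the cycles
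\[
z\times e,\qquad e\in\CH^1(E')[n],
\]
form a subgroup of $\CH^3(V\times E')$ isomorphic to $(\Z/n)^2$.

Put $Y=V\times E'\times\PP^m$, where $m=0$, or $m\in\{1,2\}$ if $n=3$. The subgroup above injects into $\CH^3(Y)$. By Theorem \ref{thm:tech}, there is a smooth hyperplane section $X\subset Y$, of dimension $6+m$, with $\rho(\sA,\sM)|_X=0$. The map $d_2$ in \eqref{eq:BO} commutes with pullback along $X\to V$. Hence $z|_X=nz'$ for some $z'\in\CH^2(X)$, and for every $e\in\CH^1(E')[n]$ we get
\[
r^3(z\times e)=nz'\cdot e|_X=z'\cdot(ne)|_X=0 .\qedhere
\]
\end{proof}

\begin{thebibliography}{KMRT98}
\bibitem[Ale22]{Ale} T. Alexandrou, \emph{On the Brauer group of a generic Godeaux surface}, arXiv:2207.08042.
\bibitem[Ant16]{Ant} B. Antieau, \emph{On the integral Tate conjecture for finite fields and representation theory}, Algebr. Geom. \textbf{3} (2016).
\bibitem[AH62]{AH} M. F. Atiyah and F. Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology \textbf{1} (1962).
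\bibitem[AG60]{AG} M. Auslander and O. Goldman, \emph{The Brauer group of a commutative ring}, Trans. Amer. Math. Soc. \textbf{97} (1960).
\bibitem[Bea09]{Bea} A. Beauville, \emph{On the Brauer group of Enriques surfaces}, Math. Res. Lett. \textbf{16} (2009).
\bibitem[BeO20]{BeO} O. Benoist and J. C. Ottem, \emph{Failure of the integral Hodge conjecture for threefolds of Kodaira dimension zero}, Comment. Math. Helv. \textbf{95} (2020).
\bibitem[BO74]{BO} S. Bloch and A. Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{7} (1974).
\bibitem[CT19]{CT} J.-L. Colliot-Th\'el\`ene, \emph{Cohomologie non ramifi\'ee dans le produit avec une courbe elliptique}, Manuscripta Math. \textbf{160} (2019).
\bibitem[CTSS83]{CTSS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and C. Soul\'e, \emph{Torsion dans le groupe de Chow de codimension deux}, Duke Math. J. \textbf{50} (1983).
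\bibitem[dJ04]{dJ} A. J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. \textbf{123} (2004).
\bibitem[Eke09]{Eke} T. Ekedahl, \emph{Approximating classifying spaces by smooth projective varieties}, preprint (2009).
\bibitem[GS17]{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, 2nd ed., Cambridge University Press, 2017.
\bibitem[GM88]{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.
\bibitem[Har75]{Har} R. Hartshorne, \emph{Equivalence relations on algebraic cycles and subvarieties of small codimension}, Proc. Sympos. Pure Math. \textbf{29}, Amer. Math. Soc., 1975.
\bibitem[Kam15]{Kam} M. Kameko, \emph{On the integral Tate conjecture over finite fields}, Math. Proc. Cambridge Philos. Soc. \textbf{158} (2015).
\bibitem[Kar91]{Kar} N. A. Karpenko, \emph{Algebro-geometric invariants of quadratic forms}, Leningrad Math. J. \textbf{2} (1991).
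\bibitem[KMRT98]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.
\bibitem[Kol92]{Kol} J. Koll\'ar, in \emph{Trento examples}, Classification of irregular varieties, Lecture Notes in Math. \textbf{1515}, Springer, 1992.
\bibitem[MS83]{MS} A. S. Merkurjev and A. A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Math. USSR-Izv. \textbf{21} (1983).
\bibitem[Nor93]{Nor} M. V. Nori, \emph{Algebraic cycles and Hodge theoretic connectivity}, Invent. Math. \textbf{111} (1993).
\bibitem[Par94]{Par} K. H. Paranjape, \emph{Cohomological and cycle-theoretic connectivity}, Ann. of Math. \textbf{139} (1994).
\bibitem[PST99]{PST} R. Parimala, R. Sridharan and M. L. Thakur, \emph{Tits' constructions of Jordan algebras and $F_4$ bundles on the plane}, Compositio Math. \textbf{119} (1999).
\bibitem[Sch00]{Sch} C. Schoen, \emph{On certain exterior product maps of Chow groups}, Math. Res. Lett. \textbf{7} (2000).
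\bibitem[Ser58]{Ser} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium Internacional de Topolog\'ia Algebraica, Mexico, 1958.
\bibitem[Tot97]{Tot97} B. Totaro, \emph{Torsion algebraic cycles and complex cobordism}, J. Amer. Math. Soc. \textbf{10} (1997).
\bibitem[Tot99]{Tot99} B. Totaro, \emph{The Chow ring of a classifying space}, Proc. Sympos. Pure Math. \textbf{67}, Amer. Math. Soc., 1999.
\end{thebibliography}
\end{document}
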